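\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\de}{\,d\mathsf e}
\newcommand{\bs}{\backslash}

\begin{document}
\title{Orbital integrals bound characters with no logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over a non-Archimedean local field of any characteristic. We show that an irreducible cuspidal character of $G$ is at most a constant times the orbital integral of the absolute value of a matrix coefficient. For $\GL_n$ this removes the logarithmic factor from a theorem of Aizenbud, Gourevitch, Kazhdan and Sayag. We prove a bound of the same kind for every representation of finite length.

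For $\GL_n$ we also find the smallest function that locally dominates all characters. Finally, we show that the constants cannot be made independent of the representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field whose residue field has $\ell$ elements. Let $\mathbf G$ be a connected reductive $F$-group and $G=\mathbf G(F)$. Nothing is assumed about the characteristic of $F$. Write $D$ for the Weyl discriminant and $G^{rss}$ for the set where $D\ne0$.

Representations are smooth and complex. The character $\chi_\pi$ of a representation of finite length is the distribution $\eta\mapsto\tr\pi(\eta)$, for a fixed Haar measure. On $G^{rss}$ it is a locally constant function, which we also denote by $\chi_\pi$.

\subsection{Orbital integrals}
\begin{itemize}
\item $\cS(G)$ is the space of functions on $G$ that are right invariant under an open subgroup and have compact support modulo the center.
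\item For $x\in G^{rss}$, let $T$ be the group of $F$-points of its connected centralizer. We give the maximal compact subgroup of $T$ volume $1$.
\item For $f\in\cS(G)$ set $\Omega(f)(x):=\int_{T\bs G}f(g^{-1}xg)\,dg$.
\end{itemize}

\subsection{Main results}

\begin{introtheorem}[\S\ref{sec:A}, \S\ref{sec:sing}]\label{thm:A}
Let $\rho$ be an irreducible cuspidal representation of $G$, and $m$ a matrix coefficient of $\rho$ with $m(1)\neq0$. There is a constant $C$ such that
$$|\chi_\rho(x)|\le C\,\Omega(|m|)(x)\qquad\text{for all }x\in G^{rss}.$$
Moreover, $|\langle\chi_\rho,\eta\rangle|\le C\int_{G^{rss}}\Omega(|m|)\,|\eta|<\infty$ for all $\eta\in C_c^\infty(G)$.
\end{introtheorem}

\begin{introtheorem}[\S\ref{sec:B}, \S\ref{sec:sing}]\label{thm:B}
For every compact open $B\subset G$ there is a non-negative $f\in C_c^\infty(G)$ with the following property. For every representation $\pi$ of finite length there is a constant $C$ such that
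$$|\chi_\pi(x)|\le C\,\Omega(f)(x)\qquad\text{for all }x\in B\cap G^{rss}.$$
Moreover, $|\langle\chi_\pi,\eta\rangle|\le C\int_{G^{rss}}\Omega(f)\,|\eta|<\infty$ for all $\eta\in C_c^\infty(B)$.
\end{introtheorem}

On compact elements, Proposition \ref{prop:compact} makes the dependence of $C$ on $\pi$ explicit.

For $\GL_n$ we can go below the orbital integral and reach the optimal bound. Let $\cC_k$ be the space of monic polynomials of degree $k$ over $F$ with non-zero constant term. Let $p(x)\in\cC_n$ be the characteristic polynomial of $x$. For $x\in G^{rss}$, let $p_1,\dots,p_r$ be the monic irreducible factors of $p(x)$, and put
$$\cR(x):=\prod_{i<j}|\res(p_i,p_j)|^{-1},$$
where $\res$ is the resultant. In particular, $\cR=1$ on elliptic elements.

\begin{introtheorem}[\S\ref{sec:C}]\label{thm:C}
Let $G=\GL_n(F)$.
\begin{enumerate}
\item For every $\pi$ of finite length there is a locally constant function $\varphi$ on the disjoint union of the spaces $\cC_{n_1}\times\dots\times\cC_{n_k}$, $\sum n_i=n$, such that
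$$\chi_\pi(x)=\sum_{p(x)=f_1\cdots f_k}\frac{\varphi(f_1,\dots,f_k)}{\prod_{i<j}|\res(f_i,f_j)|}\qquad(x\in G^{rss}).$$
The sum is over all ordered factorizations into non-constant monic polynomials.
\item For every such $\pi$ and every compact $B\subset G$, we have $|\chi_\pi|\le C\,\cR$ on $B\cap G^{rss}$ for some $C$.
\item There is a $\pi$ of finite length such that, for every compact $B$, we have $\chi_\pi\ge c\,\cR$ on $B\cap G^{rss}$ for some $c>0$.
\end{enumerate}
\end{introtheorem}

One might hope for a single constant that serves all unitary cuspidal representations in Theorems \ref{thm:B} and \ref{thm:C}. In general there is none.

\begin{introtheorem}[\S\ref{sec:D}]\label{thm:D}
Let $F$ have characteristic $2$ and $G=\GL_2(F)$. There is a compact open $B\subset G$ such that $\cR$ and every $\Omega(f)$ are bounded on $B\cap G^{rss}$, while the unitary irreducible cuspidal characters are not uniformly bounded there.
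\end{introtheorem}

\subsection{Background and motivation}
Our starting point is \cite[Theorem A]{AGKSa}. It is the second inequality of Theorem \ref{thm:A} for $\GL_n$, with $C$ replaced by a polynomial in $\val D(x)$ and the logarithmic size of $x$. In characteristic $0$ that estimate goes back to Harish-Chandra \cite{HC70}. It was used in \cite{AGKSb,AAGKS} to prove local integrability of cuspidal characters of $\GL_n(F)$.

The closest later work is \cite{AGKSc}, on tempered representations of reductive groups. It shows that if a truncated orbital integral of $|m|$ lies in $L^t_{loc}$, then the character lies in $L^s_{loc}$ for $s<t$. The loss in the exponent again comes from a logarithmic factor. Theorem \ref{thm:B} is pointwise and has no such loss. It does not need temperedness, and its majorant is the orbital integral of a compactly supported function that does not depend on $\pi$.

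To pass from pointwise bounds to bounds on distributions we need local integrability, and \S\ref{sec:sing} includes a proof. For earlier work on integrability in positive characteristic see \cite{Rod,Lem,CGH,Tsa}, the discussion of \cite{Lem} in \cite{AGKSb}, and the results announced in \cite{AGKSc}.

\subsection{Idea of the proof}
Let $x$ be elliptic in a Levi subgroup $M$, and let $A_M$ be the split center of $M$. The number $\chi_\rho(x)$ is proportional to the integral of $m(g^{-1}xg)$ over a large ball. The integrand is $A_M$-invariant. The logarithm in \cite{HC70,AGKSa} is the volume of the part of $A_M$ that remains once cuspidality has been used. We arrange the cancellation so that this volume is bounded on average.
\begin{enumerate}
\item To each parabolic subgroup $P=MN$ we attach an $N$-invariant function $c_P$ that measures position in the direction of $A_M$.
\item For any such functions, everything cancels outside a region whose size is controlled by the differences between the $c_P$.
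\item Along an $N$-orbit, position is given by logarithms of norms of polynomial maps of bounded degree. Such a logarithm has bounded mean oscillation, however large the coefficients are. We take $c_P$ to be its typical value. The differences between the $c_P$ then have bounded moments.
\item For general $\pi$ we use the character formula of Meyer and Solleveld \cite{MS10}, which builds on \cite{SS}. We read it as an integral with respect to the Euler characteristic. The role of cuspidality is then played by the vanishing of the Euler characteristic of a half-open interval.
\end{enumerate}

Step (2) is modeled on Langlands' combinatorial lemma and Arthur's truncation functions \cite{Art81}, except that our $c_P$ need not form an orthogonal family. Arthur also expressed cuspidal characters as weighted orbital integrals \cite{Art87}, and corrected the weights by logarithmic terms near singular elements \cite{Art88}. Our correction varies from one $N$-orbit to another. This is what makes it uniform over the infinitely many conjugacy classes of tori.

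\subsection{Comparison to the characteristic zero case}
In characteristic $0$ the function $|D|^{1/2}\chi_\pi$ is locally bounded \cite{HC99}, and Theorems \ref{thm:A} and \ref{thm:B} are essentially equivalent to this fact. In positive characteristic $|D|^{-1/2}$ can be much larger than $\Omega(f)$. On the set $B$ of Theorem \ref{thm:D} it is a multiple of $|\tr x|^{-1}$, so it is not even integrable.

Theorem \ref{thm:C}(1) is a global form of the local character expansion of Howe \cite{How} and Harish-Chandra \cite{HC99}. For such expansions in positive characteristic see \cite{Rod,Lem,HV}. Our proof uses no descent to centralizers, so inseparable elements need no special treatment. We do not determine the optimal majorant for groups other than $\GL_n$.

\subsection{Structure of the paper}
In \S\ref{sec:not} we collect notation and standard facts. In \S\ref{sec:part} we construct a partition of unity, and in \S\ref{sec:cut} we transfer it to the building. The pointwise bounds are proved in \S\ref{sec:A} and \S\ref{sec:B}, and extended to distributions in \S\ref{sec:sing}. Theorems \ref{thm:C} and \ref{thm:D} are proved in \S\ref{sec:C} and \S\ref{sec:D}.

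\section{Conventions and Notation}\label{sec:not}

We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$ with $C$ independent of the element $x\in G^{rss}$ and of the other running variables.

\subsection{Parabolic subgroups}
Fix a minimal parabolic subgroup $P_0=M_0N_0$. All Levi subgroups below contain $M_0$, and parabolic subgroups are written $Q=L_QN_Q$.
\begin{enumerate}
\item $A_L$ is the split center of $L$. The lattice $\Lambda_L\subset A_L$ consists of the values of the cocharacters of $A_L$ at a fixed uniformizer $\varpi$.
\item $\fa_L:=X_*(A_L)_{\mathbb R}/X_*(A_G)_{\mathbb R}$ and $\fa_Q:=\fa_{L_Q}$. These are subspaces of the Euclidean space $\fa_{M_0}$. We write $v=v_Q+v^Q$ with $v_Q\in\fa_Q$ and $v^Q\perp\fa_Q$.
\item $H_L:L\to\fa_L$ is defined by $\xi(H_L(l))=\val\xi(l)$ for rational characters $\xi$ of $L$ trivial on $A_G$.
\item $\Delta_Q$ is the set of simple roots of $Q$. It is a basis of $\fa_Q^*$, and we put $\alpha(v):=\alpha(v_Q)$. The open cone in $\fa_Q$ on which $\Delta_Q$ is positive is $\fa_Q^+$.
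\item For $Q\subset R$, the set $\Delta_Q^R$ consists of the $\alpha\in\Delta_Q$ that vanish on $\fa_R$. The remaining ones restrict bijectively onto $\Delta_R$. Let $\tau_Q^R$ be the indicator of $\{v:\alpha(v)>0\text{ for all }\alpha\in\Delta_Q^R\}$.
\end{enumerate}

\subsection{The building}\label{ssec:build}
We refer to \cite{Tit} and \cite[Chapter I]{SS}. Let $\cB$ be the reduced building of $G$. Facets are relatively open, and stabilizers are denoted by subscripts. Fix a special vertex $o$ in the apartment of $M_0$, and let $K$ be the maximal compact subgroup fixing it.

Let $\cB_L\subset\cB$ be the union of the $L$-translates of this apartment. The space $\fa_L$ acts on $\cB_L$ by translations that commute with $L$, and $\cB_L/\fa_L$ is the reduced building of $L$. We choose the sign so that $az=z+H_L(a)$ for $a\in A_L$.

Let $Q=LN$, with opposite $\bar Q=L\bar N$. Each $N$-orbit in $\cB$ meets $\cB_L$ exactly once. This gives an $L$-equivariant retraction $r_Q:\cB\to\cB_L$, which maps facets isometrically onto facets. Composing it with the projection $\cB_L\to\fa_L$ that sends $o$ to $0$, we get a Lipschitz map $H_Q:\cB\to\fa_L$. It is affine on facets, and $H_Q(ly)=H_L(l)+H_Q(y)$ for $l\in L$.

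For an integer $e\ge0$, let $U_y=U_y^{(e)}$ be the Schneider--Stuhler group of the facet of $y$. It is a compact open normal subgroup of $G_y$, and $gU_yg^{-1}=U_{gy}$. The following facts are read off from its decomposition into root subgroups \cite[I.2]{SS}, in which the factor of a root $\alpha$ depends only on $\alpha(y)$, and does so monotonically.
\begin{enumerate}
\item[(U1)] If $y$ is close enough to $z$, then $U_z\subset U_y\subset G_y\subset G_z$.
\item[(U2)] For $z\in\cB_L$ we have $U_z=(U_z\cap N)(U_z\cap L)(U_z\cap\bar N)$. When $z$ moves in a direction $v\in\fa_Q^+$, the groups $U_z\cap N$ and $N_z$ decrease, $U_z\cap L$ is constant, and $U_z\cap\bar N$ increases.
\item[(U3)] The fixed set $\Sigma_i(y)$ of $U_y^{(i)}$ is a finite convex $G_y$-stable subcomplex. For large $i$ it lies between two balls about $y$ whose radii are proportional to $i$.
\end{enumerate}

\subsection{Regular semisimple elements}
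Let $x\in G^{rss}$, with connected centralizer $T$.
\begin{enumerate}
\item[(R1)] The conjugation map $T\bs G\times(T\cap G^{rss})\to G^{rss}$ is proper and open, since it comes from a finite \'etale morphism. So for $f\in\cS(G)$ the set $\{g:f(g^{-1}xg)\ne0\}$ is compact modulo $T$. Also, $f(g^{-1}x'g)=f(g^{-1}xg)$ for all $g$, once $x'\in T$ is close enough to $x$.
\item[(R2)] Fix $f\in\cS(G)$ and an open subgroup $J$. By (R1), the functions $x'\mapsto\int_{\Lambda_G\bs G}\phi(g)f(g^{-1}x'g)\,dg$, with $\phi$ compactly supported and left $J$-invariant, are all constant on one neighborhood of $x$. Hence weak convergence of such functions near $x$ implies convergence at $x$. The same holds for sums over finitely many fixed $f$.
\item[(R3)] If $Q=LN$ and $x\in L$, the equation $w^{-1}xw=xu$ defines an automorphism $u\mapsto w=\nu_x(u)$ of the variety $N$. Its Jacobian is constant: $dw=j_Q(x)\,du$.
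\end{enumerate}

In \S\S\ref{sec:part}--\ref{ssec:compact} we conjugate $x$ so that the maximal split subtorus of $T$ is $A_M$ for a Levi subgroup $M\supset M_0$. There are finitely many such $M$, so we fix one. Put $\fa=\fa_M$ and $d=\dim\fa$. Let $\cF$ be the finite set of parabolic subgroups containing $M$.

Let $M^1\subset M$ be the common kernel of the unramified characters. The kernel of $T\to M/M^1$ is the maximal compact subgroup of $T$, and the image contains that of $\Lambda_M$. Therefore
\begin{equation}\label{eq:vol}
1\le\operatorname{vol}(\Lambda_M\bs T)\lesssim1 .
\end{equation}

\section{A partition of unity}\label{sec:part}

For an arbitrary tuple $c=(c_Q)_{Q\in\cF}$ of points of $\fa$, define integers $\psi^R(c)$ recursively by
\begin{equation}\label{eq:rec}
\sum_{Q\in\cF,\ Q\subset R}\psi^Q(c)\,\tau_Q^R(c_Q)=1\qquad(R\in\cF).
\end{equation}
This is possible because $\tau_R^R=1$.

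\begin{lemma}\label{lem:part}
Let $R\in\cF$.
\begin{enumerate}
\item $\psi^R$ is a fixed integer combination of products of indicators of conditions $\alpha(c_Q)>0$ with $Q\subset R$. It does not change when one vector of $\fa_R$ is added to all these $c_Q$.
\item If $\psi^R(c)\ne0$, then $|v^R|\lesssim\max_Q|c_Q-v|$ for every $v\in\fa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts go by induction on $R$, and (1) is immediate. For (2), put $\delta=\max_Q|c_Q-v|$. If $R$ is minimal then $v^R=0$. Otherwise suppose that $|v^R|>C\delta$ with $C$ large. We show that $\psi^R(c)=0$.

Choose a minimal $P\in\cF$ inside $R$ such that $\Delta_P^R$ is non-negative on $v$. Some $\beta\in\Delta_P^R$ satisfies $\beta(v)\gtrsim|v^R|$. Define $P\subset R'\subsetneq R$ by $\Delta_P^{R'}=\Delta_P^R\smallsetminus\{\beta\}$. Let $\Gamma$ be the set of roots of $A_M$ in $N_{R'}\cap L_R$. Each $\gamma\in\Gamma$ has $\gamma(v)\ge\beta(v)$.

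Let $Q\subsetneq R$ with $\psi^Q(c)\neq0$, and put $w=(c_Q)_Q$. By induction $|v^Q|\lesssim\delta$, so $|w-v|\lesssim\delta$. Thus $\Gamma$ is positive on $w$. This has two consequences.
\begin{itemize}
\item If $\tau_Q^R(c_Q)=1$, the roots in $L_R$ that are positive on $w$ are exactly those in $N_Q$. So $N_{R'}\subset N_Q$, that is, $Q\subset R'$.
\item If $Q\subset R'$, the only element of $\Delta_Q^R\smallsetminus\Delta_Q^{R'}$ is the restriction of a root in $\Gamma$. So $\tau_Q^R(c_Q)=\tau_Q^{R'}(c_Q)$.
\end{itemize}
It follows that
$$\sum_{Q\subsetneq R}\psi^Q(c)\tau_Q^R(c_Q)=\sum_{Q\subset R'}\psi^Q(c)\tau_Q^{R'}(c_Q)=1.$$
Now \eqref{eq:rec} gives $\psi^R(c)=0$.
\end{proof}

\section{A cutoff function adapted to $x$}\label{sec:cut}

Fix a minimal $P_1\in\cF$ and put $h:=H_{P_1}:\cB\to\fa$.

\subsection{Oscillation along unipotent orbits}
For a polynomial $\Phi$ over $F$, or a tuple of polynomials, let $[\Phi]$ be the largest absolute value of a coefficient. The next lemma is well known, cf.\ \cite{KT}.

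\begin{lemma}\label{lem:remez}
Fix $s,k\ge1$ and a ball $U\subset F^s$. For all non-zero polynomials $\Phi$ of degree at most $k$ and all $\epsilon>0$,
$$\operatorname{vol}\{u\in U:|\Phi(u)|\le\epsilon[\Phi]\}\lesssim\epsilon^{1/(sk)}.$$
\end{lemma}

\begin{proof}
Assume $[\Phi]=1$. Let $s=1$, and let $\mu>0$ be the volume in question. The set contains $k+1$ points at mutual distances $\gtrsim\mu$. Lagrange interpolation at these points gives $1\lesssim\epsilon\mu^{-k}$.

For $s>1$, expand $\Phi$ in the last variable and choose a coefficient $\Phi'$ with $[\Phi']=1$. By induction, $|\Phi'|\le\epsilon^{(s-1)/s}$ on a set of volume $\lesssim\epsilon^{1/(sk)}$. Outside this set apply the case $s=1$, with $\epsilon^{1/s}$ in place of $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $P=MN\in\cF$. There is a function $b_P:M\cap G^{rss}\to\fa$ such that, for every compact $U\subset N$,
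$$\sup_{x'\in M\cap G^{rss}}\int_U\bigl(1+|h(\nu_{x'}(u)o)-b_P(x')|\bigr)^d\,du<\infty .$$
\end{lemma}

\begin{proof}
Identify $N$ with an affine space, so that Haar measure becomes Lebesgue measure. The degree of $\nu_{x'}$ is bounded independently of $x'$. Indeed, we may check this over $\bar F$. Conjugation by $\mathbf M(\bar F)$ has bounded degree on $\mathbf N$, so we may assume that $x'$ lies in a fixed maximal torus. In root coordinates ordered by height, $\nu_{x'}^{-1}$ is then triangular of bounded degree. Hence so is $\nu_{x'}$.

For a maximal proper parabolic subgroup $Q\supset P_1$, let $v$ span the top exterior power of $\operatorname{Lie}N_Q$, inside the exterior algebra of $\operatorname{Lie}G$. The group $P_1$ acts on $v$ by a character $\xi_Q$, and the $\xi_Q$ form a basis of $\fa^*$. Take a $K$-invariant norm with $\|v\|=1$. The Iwasawa decomposition gives $\xi_Q(h(go))=\log_\ell\|g^{-1}v\|$. Thus
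$$\xi_Q\bigl(h(\nu_{x'}(u)o)\bigr)=\log_\ell\|\Phi_{Q,x'}(u)\|$$
for a non-zero polynomial map $\Phi_{Q,x'}$ of bounded degree.

Define $b_P(x')$ by $\xi_Q(b_P(x'))=\log_\ell[\Phi_{Q,x'}]$. On $U$, the difference $\log_\ell\|\Phi_{Q,x'}(u)\|-\log_\ell[\Phi_{Q,x'}]$ is uniformly bounded above. By Lemma \ref{lem:remez}, the set where it is less than $-r$ has volume exponentially small in $r$, uniformly in $x'$. So all its moments are uniformly bounded.
\end{proof}

\subsection{The functions $c_Q$}
For each facet $\sigma$ of $\cB_M/\fa$, choose $l_\sigma\in M$ such that $l_\sigma^{-1}\sigma$ lies in a fixed closed chamber. For minimal $P\in\cF$ and $y\in\cB$ put
$$c_P(y):=H_P(y)+b_P(l_\sigma^{-1}xl_\sigma),$$
where $\sigma$ contains the image of $r_P(y)$. For any other $Q\in\cF$ choose a minimal $P\in\cF$ inside $Q$, and put $c_Q:=c_P$. By construction:
\begin{itemize}
\item $c_Q$ is affine on each facet, and varies by $O(1)$ there;
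\item $c_Q(\lambda y)=c_Q(y)+H_M(\lambda)$ for $\lambda\in\Lambda_M$;
\item if $Q\subset R$, then $c_Q$ is $N_R$-invariant, and $c_Q(z+v)=c_Q(z)+v$ for $z\in\cB_{L_R}$ and $v\in\fa_R$.
\end{itemize}
Write $\psi^Q(y):=\psi^Q(c(y))$, and put
$$\psi:=\psi^G,\qquad\delta(y):=\max_Q|c_Q(y)-h(y)|.$$
The function $\delta$ is $\Lambda_M$-invariant. Let $Z$ be the union of the facets on which $\psi$ is not identically zero.

\begin{prop}\label{prop:size}
Fix $y\in\cB$ and a non-negative $f\in\cS(G)$. Then
$$\int_{\Lambda_G\bs G}1_Z(gy)\,f(g^{-1}xg)\,dg\lesssim\Omega(f)(x).$$
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to a moment bound.}
By Lemma \ref{lem:part}(2), $|h|\lesssim1+\delta$ on $Z$. The map $H_M$ identifies $\Lambda_M/\Lambda_G$ with a lattice in $\fa$. So the number of $\lambda\in\Lambda_M/\Lambda_G$ with $\lambda gy\in Z$ is $O((1+\delta(gy))^d)$. In view of \eqref{eq:vol}, it suffices to show that for each $P=MN\in\cF$
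\begin{equation}\label{eq:moment}
\int f(g^{-1}xg)\bigl(1+|h(gy)-c_P(gy)|\bigr)^d\,dg\lesssim\int f(g^{-1}xg)\,dg,
\end{equation}
with both integrals over $\Lambda_M\bs G$. By the integration formula for $G=MNK$, it is enough to prove \eqref{eq:moment} with both integrals over one coset $Ng_0$, uniformly in $g_0$.

\emph{Step 2. The bound on one coset.}
Let $\sigma$ contain the image of $r_P(g_0y)$, and put $x'=l_\sigma^{-1}xl_\sigma$. For a suitable $\lambda\in\Lambda_M$, the point $(\lambda l_\sigma)^{-1}r_P(g_0y)$ lies in a fixed bounded set. The action of $G/\Lambda_G$ on $\cB$ is proper. So, after changing $\lambda$ by an element of $\Lambda_G$, we have $Ng_0=\lambda l_\sigma Ng_1$ with $g_1$ in a fixed compact set.

Parametrize the coset by $g=\lambda l_\sigma\nu_{x'}(u)g_1$. By (R3) this multiplies both sides of \eqref{eq:moment} by the same constant. We have
$$f(g^{-1}xg)=f(g_1^{-1}x'ug_1)=:\phi(u),$$
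$$h(gy)-c_P(gy)=h(\nu_{x'}(u)o)-b_P(x')+O(1).$$
If $\phi(u)\neq0$, then $x'u$ lies in the product of $\Lambda_G$ and a fixed compact subset of $P$. So $\phi$ is supported in a fixed compact set $U\subset N$. It is also right invariant under a fixed open subgroup of $N$, whence $\sup\phi\lesssim\int\phi$. Lemma \ref{lem:osc} now gives \eqref{eq:moment}.
\end{proof}

\subsection{The remaining pieces}
For $t>0$ and $Q\subset R$ in $\cF$, let $\psi_{Q,R}$ be the product of $\psi^Q$ with the indicator of the conditions
$$0<\alpha(c_Q)\le t\quad(\alpha\in\Delta_Q^R),\qquad\alpha(c_Q)>t\quad(\alpha\in\Delta_Q\smallsetminus\Delta_Q^R).$$
This function on $\cB$ is $N_Q$-invariant, hence $N_R$-invariant. We have $\psi_{G,G}=\psi$, and \eqref{eq:rec} gives
\begin{equation}\label{eq:unity}
1=\psi+\sum_{Q\ne G}\ \sum_{R\supset Q}\psi_{Q,R}.
\end{equation}

No uniformity in $x$ is claimed, or needed, in the next lemma.

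\begin{lemma}\label{lem:pieces}
Let $Y\subset\cB$ be bounded modulo $\Lambda_M$, and let $y_0\in\cB$. There is $t>0$ such that, for all large $i$, the complex $\Sigma=\Sigma_i(y_0)$ satisfies the following identities on $Y$:
\begin{enumerate}
\item $1_\Sigma\,\psi_{Q,G}=\psi_{Q,G}$ for all $Q$;
\item $1_\Sigma\,\psi_{Q,R}=(1_\Sigma\circ r_R)\,\psi_{Q,R}$ for all $Q\subset R\neq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in Y$ with $\psi_{Q,R}(y)\ne0$. Write $y=\lambda y_1$ with $\lambda\in\Lambda_M$ and $y_1$ in a fixed finite union of facets. The function $\delta$ is bounded on $Y$. So by Lemma \ref{lem:part}(2), the distance from $H_M(\lambda)$ to $w:=c_Q(y)_Q$ is bounded independently of $y$ and $t$.

Let $R\ne G$. We have $y_1=u\,r_R(y_1)$ with $u$ in a fixed finite subset of $N_R$, so $y=(\lambda u\lambda^{-1})r_R(y)$. Every root of $A_M$ in $N_R$ exceeds $t$ on $w$. For $t$ large enough, $\lambda u\lambda^{-1}$ therefore lies in $G_{y_0}$ and preserves $\Sigma$. This gives (2).

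Fix such a $t$ and let $R=G$. Then $w$ is bounded, hence so is $y$. This gives (1).
\end{proof}

\section{Cuspidal representations -- Proof of the pointwise bound in Theorem \ref{thm:A}}\label{sec:A}

For $\Sigma=\Sigma_i(o)$ put
$$\mathcal A_i(m)(x):=\int_{\Lambda_G\bs G}1_\Sigma(go)\,m(g^{-1}xg)\,dg .$$
By Harish-Chandra's formula, $\mathcal A_i(m)$ converges weakly to a positive multiple of $m(1)\chi_\rho$. This formula is a consequence of Schur orthogonality and holds in all characteristics; see \cite[Theorem 9]{HC70} and \cite[\S3]{AGKSa}. By (R2) the convergence also holds at $x$.

By (R1), the set $Y=\{go:m(g^{-1}xg)\ne0\}$ is bounded modulo $\Lambda_M$. Take $t$ and $i$ as in Lemma \ref{lem:pieces}, and insert \eqref{eq:unity} into the integral. Each term with $Q\ne G$ becomes an absolutely convergent integral
$$\int_{\Lambda_G\bs G}\Psi(go)\,m(g^{-1}xg)\,dg,$$
where $\Psi$ is invariant under the unipotent radical $N$ of a proper member of $\cF$. That member is $Q$ if $R=G$, and $R$ otherwise. The integral vanishes, because (R3) and cuspidality give
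$$\int_Nm(g^{-1}w^{-1}xwg)\,dw=\mathrm{const}\cdot\int_Nm(g^{-1}xug)\,du=0 .$$
Hence for large $i$
$$\mathcal A_i(m)(x)=\int_{\Lambda_G\bs G}\psi(go)\,m(g^{-1}xg)\,dg .$$
Since $|\psi|\lesssim1_Z$, Proposition \ref{prop:size} gives $|\chi_\rho(x)|\lesssim\Omega(|m|)(x)$.\qed

\section{General representations -- Proof of the pointwise bound in Theorem \ref{thm:B}}\label{sec:B}

Let $(\pi,V)$ have finite length. Choose $e$ such that the spaces $V^{U_y}$, where $U_y=U_y^{(e)}$, span $V$. For a compact subgroup $U$, let $\langle U\rangle$ be the operator of averaging over $U$.

\subsection{The character as an Euler integral}

\begin{thm}[{\cite[Theorems 2.4 and 2.12]{MS10}}]\label{thm:MS}
Let $\Sigma\subset\cB$ be a finite convex subcomplex, and put $V_\Sigma=\sum_{y\in\Sigma}V^{U_y}$.
\begin{enumerate}
\item The cellular chain complex of $\Sigma$ with coefficients $\sigma\mapsto V^{U_\sigma}$ is a resolution of $V_\Sigma$.
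\item The operator $\sum_{\sigma\subset\Sigma}(-1)^{\dim\sigma}\langle U_\sigma\rangle$ is a projection of $V$ onto $V_\Sigma$.
\end{enumerate}
\end{thm}

Consider functions on $\cB$ that are supported on finitely many facets, take finitely many values, and have semialgebraic level sets. The \emph{Euler integral} $\int\phi\de$ is the linear functional on them that gives an open $k$-cell the mass $(-1)^k$. It satisfies Fubini's theorem for semialgebraic maps \cite[Chapter 4]{vdD}. A half-open interval has mass $0$.

Put $\theta_x(y):=\tr(x\,|\,V^{U_y})$ if $xy=y$, and $\theta_x(y):=0$ otherwise. If $x$ preserves a facet $\sigma$, then the fixed set $\sigma^x$ is an open cell, and $x$ acts on the orientation of $\sigma$ by $(-1)^{\dim\sigma-\dim\sigma^x}$. So for $x\in G_{y_0}$ and $\Sigma=\Sigma_i(y_0)$, Theorem \ref{thm:MS}(1) gives
$$\tr(x\,|\,V_\Sigma)=\int1_\Sigma\,\theta_x\de.$$
For $\eta\in C_c^\infty(G_{y_0})$, the image of $\pi(\eta)$ lies in $V_\Sigma$ when $i$ is large. Thus these functions of $x$ converge weakly to $\chi_\pi$ on $G_{y_0}$. Grouping the facets into $G$-orbits shows that (R2) applies to them. We obtain the formula of \cite{MS10} in the form
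\begin{equation}\label{eq:char}
\chi_\pi(x)=\lim_{i\to\infty}\int1_{\Sigma_i(y_0)}\,\theta_x\de\qquad(x\in G_{y_0}\cap G^{rss}).
\end{equation}

The next lemma replaces cuspidality.

\begin{lemma}\label{lem:half}
Let $R=LN\in\cF$. For $z\in\cB_L$ put $\beta_R(z):=\sum_{y\in Nz}\theta_x(y)$. This sum is finite, and it vanishes unless $xz=z$. For $v\in\fa_R^+$, the function $s\mapsto\beta_R(z+sv)$ has Euler integral $0$ over every interval $(a,b]$.
\end{lemma}

\begin{proof}
If $x$ fixes a point of $Nz$ then it fixes $z$, since $r_R$ commutes with $x$. So we may assume $xz=z$. Then $x$ fixes all of $z+\fa_R$. By (R3) the sum is finite, and
$$\beta_R(z)=\frac{j_R(x)}{\operatorname{vol}N_z}\int_{N_z}\tr(xu\,|\,V^{U_z})\,du=j_R(x)\tr(x\,|\,V^{U_zN_z}).$$
Let $z'=z-\epsilon v$ with $\epsilon>0$ small. By (U1) and (U2),
$$N_{z'}=N_z,\qquad U_z\subset U_{z'},\qquad U_{z'}\cap\bar R\subset U_z,\qquad U_{z'}\cap N\subset N_z.$$
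Thus $U_{z'}N_{z'}=U_zN_z$, and $\beta_R(z')=\beta_R(z)$. So $s\mapsto\beta_R(z+sv)$ is a left continuous step function. The interval $(a,b]$ splits into finitely many half-open intervals on which it is constant.
\end{proof}

\subsection{Elements that fix a point of the building}\label{ssec:compact}
Let $\sigma_1,\dots,\sigma_s$ represent the $G$-orbits of facets, and put $f_G:=\sum_k1_{G_{\sigma_k}}\in\cS(G)$.

\begin{prop}\label{prop:compact}
There is a constant $C_G$, independent of $\pi$ and $e$, such that every $x\in G^{rss}$ with a fixed point in $\cB$ satisfies
$$|\chi_\pi(x)|\le C_G\cdot\max_y|\theta_x(y)|\cdot\Omega(f_G)(x).$$
In particular, $|\chi_\pi(x)|\le C_G\cdot\max_k\dim V^{U_{\sigma_k}}\cdot\Omega(f_G)(x)$ if $x$ lies in a compact subgroup.
\end{prop}

\begin{proof}
By (R1) applied to $f_G$, the fixed set $Y=\cB^x$ is bounded modulo $\Lambda_M$. Choose $y_0\in Y$, and take $t$ and $\Sigma$ as in Lemma \ref{lem:pieces}. We claim that $\int1_\Sigma\,\psi_{Q,R}\,\theta_x\de=0$ whenever $Q\neq G$.

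\emph{Case 1: $R=G$.} By Lemma \ref{lem:pieces}(1) and Fubini's theorem for $r_Q$, the integral equals $\int_{\cB_{L_Q}}\psi_{Q,G}\,\beta_Q\de$. Fix $v\in\fa_Q^+$. On a line $s\mapsto z+sv$ the function $\psi^Q$ is constant, and each $\alpha(c_Q)$ with $\alpha\in\Delta_Q$ is affine and increasing. So $\psi_{Q,G}$ restricts to a multiple of the indicator of an interval $(a,b]$. By Lemma \ref{lem:half}, every such line contributes $0$.

\emph{Case 2: $R\ne G$.} By Lemma \ref{lem:pieces}(2) and Fubini's theorem for $r_R$, the integral equals $\int_{\cB_{L_R}}1_\Sigma\,\psi_{Q,R}\,\beta_R\de$. Consider an $\fa_R$-orbit on which the integrand is not identically zero. It lies in $Y$. Let $z$ be its unique point with $\alpha(c_Q(z))=t$ for all $\alpha\in\Delta_Q\smallsetminus\Delta_Q^R$. On this orbit
$$\psi_{Q,R}=\psi_{Q,G}(z)\cdot1_{z+\fa_R^+}.$$
Thus $\psi_{Q,G}(z)\ne0$, and $z\in\Sigma$ by Lemma \ref{lem:pieces}(1). The cone $z+\fa_R^+$ is fibered into open rays $\{z+sv:s>0\}$. Since $\Sigma$ is compact and convex, it meets each ray in an interval $(0,b]$ or not at all. By Lemma \ref{lem:half}, every ray contributes $0$.

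This proves the claim. From \eqref{eq:unity} and \eqref{eq:char} we get
$$\chi_\pi(x)=\int\psi\,\theta_x\de .$$
Let $\sigma$ be an $x$-stable facet. The function $\theta_x$ is constant on $\sigma^x$. By Lemma \ref{lem:part}(1), $\psi|_{\sigma^x}$ is a signed sum of a bounded number of indicators of relatively open convex polytopes. So $\sigma$ contributes $O(\max|\theta_x|)$, and it contributes nothing unless $\sigma\subset Z$.

Let $y_k$ be the barycenter of $\sigma_k$. The number of $x$-stable facets in $Z$ is
$$\sum_k\operatorname{vol}(\Lambda_G\bs G_{\sigma_k})^{-1}\int_{\Lambda_G\bs G}1_Z(gy_k)\,1_{G_{\sigma_k}}(g^{-1}xg)\,dg.$$
By Proposition \ref{prop:size} this is $O(\Omega(f_G)(x))$. None of the implied constants involves $\pi$ or $e$.
\end{proof}

\subsection{Arbitrary elements}
Let $x\in G^{rss}$ be conjugate to an element of $B$. Let $Q=LN$ be the parabolic subgroup contracted by $x$, so that $x\in L$ is compact modulo the center of $L$. After conjugation we may assume that $Q$ is standard. Casselman's theorem (\cite{Cas}, see also \cite[\S7]{MS12}) states that $\chi_\pi(x)=\chi_{\pi_N}(x)$. Here $\pi_N$ is the unnormalized Jacquet module, which has finite length.

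Take a faithful representation of $\mathbf G$. The determinants on its $A_L$-weight spaces generate a subgroup of finite index in the group of rational characters of $L$. At $x$ they are products of eigenvalues of an element of $B$, so their valuations are bounded. Hence all $L$-conjugates of $x$ in the support of $f_L$ lie in a compact open set $\omega_L\subset L$ that depends only on $B$.

Apply Proposition \ref{prop:compact} to $L$ and $\pi_N$. The traces that occur are traces of elements of $\omega_L$ in finitely many finite dimensional smooth representations, so they are bounded. Writing $\Omega^L$ for orbital integrals on $L$, we get
$$|\chi_\pi(x)|\lesssim\Omega^L(1_{\omega_L})(x)\lesssim\Omega(1_{K\omega_LK})(x).$$
The second inequality comes from restricting the integral over $T\bs G$ to $T\bs L(N\cap K)K$. So we may take $f=\sum_L1_{K\omega_LK}$.\qed

\section{The singular set -- End of the proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:sing}

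The remaining assertions follow from the pointwise bounds and the next proposition.

\begin{prop}\label{prop:int}
\begin{enumerate}
\item For $f\in\cS(G)$, the function $\Omega(f)$ is locally integrable on $G$.
\item For $\pi$ of finite length and $\eta\in C_c^\infty(G)$, we have $\langle\chi_\pi,\eta\rangle=\int_{G^{rss}}\chi_\pi\,\eta$.
\end{enumerate}
\end{prop}

As in \cite{HC70,AGKSa,AGKSc}, we work with balls whose radius is linear in $\val D$. Embed $\mathbf G$ in a general linear group so that $K$ consists of integral matrices. Let $K_i\subset K$ be the congruence subgroups. For $g\in\mathbf G(\bar F)$, let $ov(g)$ be $\log_\ell$ of the largest absolute value of an entry of $g$ or $g^{-1}$.

Let $\Xi$ be Harish-Chandra's spherical function. It is positive, bi-$K$-invariant and invariant under inversion. By \cite[II.1]{Wal},
\begin{equation}\label{eq:Xi}
\int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g'),\qquad\int_{ov(g)\le i}\Xi(g)^2\,dg\lesssim(1+i)^{O(1)}.
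\end{equation}
Each matrix coefficient of an irreducible tempered representation is $O(\Xi)$, see \cite{CHH}.

\begin{lemma}\label{lem:thin}
Let $D'$ be a non-zero conjugation invariant regular function on $\mathbf G$, and let $B\subset G$ be compact. There is $\epsilon>0$ such that, for all $g\in G$ and $i\ge0$,
$$\int_{B\cap\{|D'|\le\ell^{-i}\}}\Xi(g^{-1}xg)\,dx\lesssim\ell^{-\epsilon i}\,\Xi(g)^2 .$$
\end{lemma}

\begin{proof}
We may assume $B=KBK$. By the Cartan decomposition we may also assume $g^{-1}\omega g\subset K$, where $\omega$ is a fixed open subgroup of $P_0\cap K$. The measure $1_B(x)\Xi(g^{-1}xg)\,dx$ is then right $\omega$-invariant. By \eqref{eq:Xi} its mass is $\Xi(g)^2\int_B\Xi$. So it suffices to find a probability measure on $\omega$ that gives the set $\{q:|D'(xq)|\le\ell^{-i}\}$ mass $O(\ell^{-\epsilon i})$, uniformly in $x\in B$.

The function $D'$ does not vanish identically on any coset $x\mathbf P_0$. Otherwise, by invariance, it would vanish on $\mathbf Bx\mathbf B$ for a Borel subgroup $\mathbf B\subset\mathbf P_0$ over $\bar F$. The closure of this cell contains $\mathbf B$, which meets every conjugacy class. This would force $D'=0$.

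The group $\mathbf P_0$ is unirational over $F$, as it is the product of a reductive group and an affine space. After translating and rescaling, we get a dominant rational map $q$ from an affine space to $\mathbf P_0$ that is regular on the unit ball and maps it into $\omega$. Write $D'(xq(z))=\Phi_x(z)/\Psi(z)$, with $\Psi$ a fixed polynomial. The polynomials $\Phi_x$ are non-zero, have bounded degree, and depend continuously on $x$. So $[\Phi_x]\gtrsim1$ on $B$. By Lemma \ref{lem:remez}, the image under $q$ of Haar measure on the unit ball has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}(1)]
It suffices to show that $\Omega(1_B)$ is integrable over $B$, for $B$ compact and open. Let $x\in B$ with $|\val D(x)|\le i$, where $i\ge1$. Let $\Lambda_T$ be the lattice in the maximal split subtorus of $T$, defined like $\Lambda_L$. We claim that if $g^{-1}xg\in B$, then $ov(\lambda g)=O(i)$ for some $\lambda\in\Lambda_T$.

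Fix a maximal torus $\mathbf T_0$ over $\bar F$. The conjugation map $\mathbf G/\mathbf T_0\times\mathbf T_0^{rss}\to\mathbf G^{rss}$ is finite, and $\mathbf G\to\mathbf G/\mathbf T_0$ has Zariski local sections. By \cite[\S18]{Kot} over the valued field $\bar F$, all preimages of a point under a map of the first kind have polynomially bounded norm, and so does some preimage under a map of the second kind. Apply this to $x$ and to $g^{-1}xg$. We get $g_1$ with $g_1\mathbf T_0g_1^{-1}=\mathbf T$, and $g_2\in g^{-1}g_1\mathbf T_0(\bar F)$, both with $ov=O(i)$. Thus $g=sg'$, where $s\in\mathbf T(\bar F)$ and $g'=g_1g_2^{-1}$.

Let $v:\mathbf T(\bar F)\to X_*(\mathbf T)_{\mathbb R}$ be the valuation map. Norm its target by the largest absolute value of a weight of our embedding. Then $|v(s')|\le ov(s')\le|v(s')|+O(i)$ for all $s'\in\mathbf T(\bar F)$. For $\gamma\in\operatorname{Aut}(\bar F/F)$ we have $\gamma(s)^{-1}s=\gamma(g')g'^{-1}$, so $|v(s)-\gamma v(s)|=O(i)$. Averaging over $\gamma$, we see that $v(s)$ is within $O(i)$ of the Galois invariant subspace. In that subspace $v(\Lambda_T)$ is a lattice, and it belongs to one of finitely many isometry classes. So $|v(\lambda s)|=O(i)$ for some $\lambda$, which proves the claim.

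By the claim and \eqref{eq:vol}, $\Omega(1_B)(x)\lesssim\int_{ov(g)\le Ci}\Xi(g^{-1}xg)\,dg$. By Lemma \ref{lem:thin} and \eqref{eq:Xi}, the integral of $\Omega(1_B)$ over $B\cap\{\val D=i\}$ is $O(i^{O(1)}\ell^{-\epsilon i})$. This is summable. On $B\cap\{\val D\le0\}$ the function is bounded, by the same inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}(2)]
For $D'$ as in Lemma \ref{lem:thin}, put $\eta_i=\eta\cdot1_{\{|D'|\le\ell^{-i}\}}$. We show that $\langle\chi_\pi,\eta_i\rangle\to0$. For $D'=D$ this implies the assertion, because $\chi_\pi\eta$ is integrable on $G^{rss}$ by part (1) and \S\ref{sec:B}.

\emph{Step 1. For some $C$ and all $i\ge1$, we have $V^{K_i}\subset V_\Sigma$ with $\Sigma=\Sigma_{Ci}(o)$} (cf.\ \cite[\S8]{MS12}).

The space $V^{K_i}$ is spanned by the $K$-translates of the spaces $\langle K_i\rangle V^{U_y}$ with $y-o$ dominant. Suppose $\alpha(y-o)>C'i$ for a simple root $\alpha$. Let $Q=LN$ be the standard maximal parabolic subgroup attached to $\alpha$. Move $y$ along $-\fa_Q^+$ to the point $y'$ with $\alpha(y'-o)=C'i$. If $C'$ is large, then $U_{y'}\cap N\subset K_i$. Also $U_{y'}\cap\bar Q\subset U_y$, by (U2). So $\langle K_i\rangle=\langle K_i\rangle\langle U_{y'}\rangle$ on $V^{U_y}$, and we may replace $y$ by $y'$.

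Doing this for each simple root brings $y$ within $O(i)$ of $o$. The step follows from (U3), since $V_\Sigma$ is $K$-stable.

\emph{Step 2. Irreducible tempered $\pi$.}

The function $\eta_i$ is bi-$K_{i+O(1)}$-invariant. By Step 1 and Theorem \ref{thm:MS}(2),
$$\langle\chi_\pi,\eta_i\rangle=\sum_\sigma(-1)^{\dim\sigma}\int\eta_i(x)\tr\bigl(\langle U_\sigma\rangle\pi(x)\bigr)\,dx,$$
where each facet in the sum has the form $\sigma=g\sigma_k$ with $ov(g)=O(i)$. The trace equals $\tr(\langle U_{\sigma_k}\rangle\pi(g^{-1}xg))$, which is $O(\Xi(g^{-1}xg))$. By Lemma \ref{lem:thin} and \eqref{eq:Xi}, the sum is $O(i^{O(1)}\ell^{-\epsilon i})$.

\emph{Step 3. General $\pi$.}

By the Langlands classification, $\chi_\pi$ is a linear combination of characters induced from twists of irreducible tempered representations $\pi'$ of Levi subgroups $L$ by unramified characters $\mu$. Such an induced character takes the value $\langle\chi_{\pi'},\mu\,\eta_i^L\rangle$ on $\eta_i$, where the superscript denotes the normalized constant term of the $K$-average. Since $D'(lu)=D'(l)$ for $l\in L$ and $u\in N$, we have $\eta_i^L=\eta^L\cdot1_{\{|D'|\le\ell^{-i}\}}$. Now apply Step 2 to $L$ and the non-zero function $D'|_{\mathbf L}$.
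\end{proof}

\section{The optimal bound for $\GL_n$ -- Proof of Theorem \ref{thm:C}}\label{sec:C}

Let $L=\prod\GL_{n_i}(F)$ be a standard Levi subgroup. Let $p_L:L\to\cC_L:=\prod\cC_{n_i}$ be the characteristic polynomial map. Write $\bar{\mathcal H}(L)$ for the coinvariants of $C_c^\infty(L)$ under conjugation. We use four results, all valid in every characteristic.
\begin{enumerate}
\item[(a)] A function whose trace vanishes in every irreducible representation is zero in $\bar{\mathcal H}(L)$ (Kazhdan; see \cite{Kaz} and \cite[Theorem 2.8]{CH}).
\item[(b)] $C_c^\infty(L)$ is the direct sum of its Bernstein components, which are two-sided ideals \cite{Ber}.
\item[(c)] The Grothendieck group of $L$ is spanned by properly induced representations and essentially square integrable ones. A component contains finitely many of the latter up to unramified twist \cite{Zel}.
\item[(d)] Let $\mathbb D$ be a central division algebra of dimension $k^2$ over $F$. For every irreducible essentially square integrable $\pi$ of $\GL_k(F)$, there is a finite dimensional representation $\pi'$ of $\mathbb D^\times$ such that $\chi_\pi(x)=(-1)^{k-1}\chi_{\pi'}(x')$ whenever $x$ and $x'$ have the same separable (reduced) characteristic polynomial \cite{DKV,Bad}.
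\end{enumerate}

For a standard Levi subgroup $M\subset L$, the constant term $f\mapsto f^M$ induces a map $\bar{\mathcal H}(L)\to\bar{\mathcal H}(M)$. Its transpose $\Ind_M^L$ acts on invariant distributions. It is transitive, and it agrees with normalized parabolic induction on characters. Call a distribution $\Theta$ \emph{finite} if $\Theta=\Theta\circ E$, where $E$ is the projection onto finitely many Bernstein components.

\begin{prop}\label{prop:exp}
Every finite invariant distribution $\Theta$ on $L$ has the form
$$\Theta=\sum_{M\subset L}\Ind_M^L(\varphi_M\circ p_M)$$
with locally constant functions $\varphi_M$ on $\cC_M$.
\end{prop}

\begin{proof}
We use induction on $L$. For a tuple $j=(j_i)$ of integers, let $L^j$ be the set where the determinant of the $i$-th block has valuation $j_i$. The projections $E$ commute with multiplication by unramified characters, hence with multiplication by $1_{L^j}$. It is enough to expand each $1_{L^j}\Theta$. Indeed, we can then cut each $\varphi_M$ down to $p_M(M\cap L^j)$ and sum over $j$. So assume that $\Theta=\Theta\circ E$ is supported on $L^j$.

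Let $W\subset C_c^\infty(L^j)$ consist of the $f$ such that $f^M=0$ in $\bar{\mathcal H}(M)$ for all $M\ne L$. Let $\cC_L^j\subset\cC_L$ be the compact open set on which, for each $i$, all roots of the $i$-th polynomial have valuation $j_i/n_i$.

\emph{Step 1. On $W$, the distribution $\Theta$ is a combination of essentially square integrable characters.}

Let $\pi_1,\dots,\pi_r$ represent, up to unramified twist, the essentially square integrable representations in the components of $E$. Suppose that $f\in W$ is killed by all $\chi_{\pi_i}$. It is then killed by their unramified twists, since it is supported on $L^j$. By (c) all traces of $Ef$ vanish, and by (a) we get $\Theta(f)=\Theta(Ef)=0$. Hence $\Theta=\sum a_i\chi_{\pi_i}$ on $W$, for some scalars $a_i$.

\emph{Step 2. On $W$ we have $\Theta=\varphi\circ p_L$ for some $\varphi\in C_c^\infty(\cC_L^j)$.}

By the Skolem--Noether theorem, a character $\chi_{\pi'}$ as in (d) depends only on the reduced characteristic polynomial. It is locally constant on all of $\mathbb D^\times$, and the elements of a given valuation form a compact set. So it descends to a locally constant function on a closed subset of $\cC_k$. Applying this block by block, we get a locally constant function on a closed subset of $\cC_L^j$, and we extend it to $\cC_L^j$. This gives $\varphi$ with $\varphi\circ p_L=\sum a_i\chi_{\pi_i}$ on the regular elliptic elements of $L^j$.

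By parabolic descent, the non-elliptic regular orbital integrals of any $f\in W$ vanish. The step now follows from Proposition \ref{prop:int}(2) and the Weyl integration formula.

\emph{Step 3. The distribution $\varphi\circ p_L$ is finite.}

For a facet $\sigma$ of the reduced building of $L$, put $\phi_\sigma(x)=(-1)^{\dim\sigma^x}\varphi(p_L(x))$ if $x\sigma=\sigma$, and $\phi_\sigma(x)=0$ otherwise. These functions lie in $C_c^\infty(L)$, and up to conjugation there are finitely many of them. So by (b), one projection $E'$ satisfies $\int\phi_\sigma\cdot E'f=\int\phi_\sigma\cdot f$ for all $\sigma$ and $f$.

Let $\Sigma$ be a finite convex subcomplex. Then $\sum_{\sigma\subset\Sigma}\phi_\sigma(x)$ is $\varphi(p_L(x))$ times the Euler characteristic of $\Sigma^x$, a set that is empty or contractible. Every $x\in p_L^{-1}(\cC_L^j)$ is compact modulo the center, and so has a fixed point. As $\Sigma$ exhausts the building, the sums therefore converge boundedly to $\varphi\circ p_L$. So this distribution is unchanged by $E'$.

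\emph{Step 4. The difference is induced.}

The distribution $\Theta':=\Theta-\varphi\circ p_L$ is finite, say $\Theta'=\Theta'\circ E''$. It is supported on $L^j$ and kills $W$. So it kills the kernel of $\bar{\mathcal H}(L)\to\bigoplus_{M\ne L}\bar{\mathcal H}(M)$. By linear algebra, $\Theta'=\sum_{M\ne L}\Ind_M^L\Theta_M$ for some invariant distributions $\Theta_M$.

Let $E_M$ be the projection onto the finitely many components of $M$ that induce into the components of $E''$. The functions $(E''f)^M$ and $E_M(f^M)$ have the same traces, so by (a) they agree in $\bar{\mathcal H}(M)$. We may thus replace $\Theta_M$ by the finite invariant distribution $\Theta_M\circ E_M$. The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $M$ have blocks of sizes $n_1,\dots,n_k$. The $M$-conjugacy classes in $M$ that are $G$-conjugate to $x\in G^{rss}$ correspond to the factorizations $p(x)=f_1\cdots f_k$ with $\deg f_i=n_i$. By the Weyl integration formula, as in \cite{vD}, the distribution $\Ind_M^G(\varphi_M\circ p_M)$ is given on $G^{rss}$ by the function
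\begin{equation}\label{eq:ind}
x\mapsto\sum_{p(x)=f_1\cdots f_k}\varphi_M(f_1,\dots,f_k)\prod_{i<j}\frac{|f_i(0)|^{n_j/2}\,|f_j(0)|^{n_i/2}}{|\res(f_i,f_j)|}.
\end{equation}
The numerators are positive and locally constant. So Proposition \ref{prop:exp}, applied to $\chi_\pi$, gives (1).

For $x\in B$, the monic factors of $p(x)$ stay in compact subsets of the spaces $\cC_k$. Hence $\varphi$ is bounded on them, and all resultants are bounded above. By multiplicativity, each denominator in (1) is a product of some of the numbers $|\res(p_i,p_j)|$, $i<j$, each used at most once. This gives (2).

For (3), take $\pi=\bigoplus_M\Ind_M^G1$. All terms in \eqref{eq:ind} are then positive, and the factorization into irreducible polynomials contributes at least $c\,\cR(x)$.
\end{proof}

\section{Dependence on the representation -- Proof of Theorem \ref{thm:D}}\label{sec:D}

Let $\mathfrak p$ be the maximal ideal of the ring of integers, and $\mathfrak I$ the standard Iwahori order. Put
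$$\Pi=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\qquad I=\mathfrak I^\times,\qquad I^k=1+\Pi^k\mathfrak I,\qquad B=\Pi I .$$
The group $\tilde I=\Pi^{\mathbb Z}I$ is the stabilizer of an edge of the tree. Every $x\in B$ reverses this edge, so it moves a point at distance $s$ from the midpoint by $2s$. Hence, for $f\in\cS(G)$, the condition $f(g^{-1}xg)\ne0$ confines $g$ to a compact subset of $\Lambda_G\bs G$ that is independent of $x\in B$. So $\Omega(f)$ is bounded on $B\cap G^{rss}$. Also $\cR=1$ there, since $p(x)$ is an Eisenstein polynomial.

The field $E=F[\Pi]$ is inseparable over $F$, so the trace vanishes on it. Let $k=2r+1$ and $J=E^\times I^k$. Let $\psi_F$ be an additive character of level one. We use the following facts from \cite[\S15]{BH}.
\begin{itemize}
\item The character $1+y\mapsto\psi_F(\tr\Pi^{1-2k}y)$ of $I^k$ is intertwined exactly by $J$.
\item It extends to a unitary character $\kappa$ of $J$.
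\item The representation $\rho_r$ compactly induced from $\kappa$ to $G$ is irreducible and cuspidal.
\end{itemize}

Let $\lambda$ be the representation of $\tilde I$ induced from $\kappa$. Then $\rho_r$ is a direct sum of translates of $\lambda$, indexed by the edges. An element of $B$ preserves only one edge, so $\chi_{\rho_r}=\chi_\lambda$ on $B$. By Mackey's criterion $\lambda|_I$ is irreducible. By Schur orthogonality, the mean of $|\chi_\lambda|^2$ over $B=\Pi I$ is therefore $1$.

On $B$, the function $\chi_\lambda$ is supported on conjugates of $J\cap B\subset E+\varpi^{r+1}\mathfrak I$. So it vanishes unless $\tr x\in\mathfrak p^{r+1}$. As $x$ ranges over $B$, its trace is equidistributed in $\mathfrak p$. Thus the support occupies a proportion at most $\ell^{-r}$ of $B$. It follows that $|\chi_{\rho_r}|\ge\ell^{r/2}$ on a non-empty open subset of $B$, and such a subset meets $G^{rss}$.\qed

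\end{document}
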